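\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EP}{\mathcal{EP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ratio}{Ratio}
\DeclareMathOperator{\Link}{Link}

\newtheorem{Thm}{Theorem}
\newtheorem{theorem}[Thm]{Theorem}
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{corollary}[Thm]{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Single equations in nilpotent groups of large step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ we find a number $c(n)$ such that single equations are undecidable in every torsion-free nilpotent group with $n$ generators and step at least $c(n)$. To do this we prove a uniform form of Hilbert's Tenth Problem: one polynomial with parameters defines $\Z$ in the ring of integers of every number field. Thus all of these rings have undecidable equations of the same bounded degree in the same number of unknowns.
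\end{abstract}
\maketitle

\section{Introduction}

\subsection{The equation problems}

An equation over a group $G$ has the form $w=1$, with $w$ a word in unknowns and elements of $G$. Following Duchin, Liang, and Shapiro \cite{dls}, we write $\EP_1$ for the problem of deciding whether one equation has a solution in $G$, and $\EP$ for the same problem for finite systems. Their paper raises the question of which nilpotent groups have algorithms for these problems. (Our nilpotent groups are always finitely generated.) Here is what we have found in the literature.

\medskip

{\bf Single equations}
\begin{itemize}
\item $\EP_1$ is decidable in two-step groups with rank-one commutator \cite{dls}, and in their finite extensions (Levine \cite{levine});
\item it is undecidable in various free nilpotent groups of large step or large rank (Roman'kov \cite{rom77}, Repin \cite{repin}, Truss \cite{truss});
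\item it is undecidable in specially constructed groups of step three (Repin \cite{repin}) and step two (Roman'kov \cite{rom16}).
\end{itemize}

{\bf Systems of equations}
\begin{itemize}
\item $\EP$ is undecidable in non-abelian free nilpotent groups \cite{dls};
\item in fact it is undecidable in every nilpotent group that is not virtually abelian (Garreta--Miasnikov--Ovchinnikov \cite{gmo}, combined with \cite{kp} or \cite{abhs}).
\end{itemize}

So the answer for systems is complete, while the negative results for single equations concern groups that are free or have been built for the purpose. The method used for systems isolates a ring inside the group by imposing many conditions at once, and the Heisenberg group shows that this cannot always be done with one equation.

Our main result (Theorem~\ref{main}) makes no assumption on the relations of the group: {\em for every $n$ there is a $c(n)$ such that $\EP_1$ is undecidable in every $n$-generator torsion-free nilpotent group of step at least $c(n)$.} In particular, the $n$-generator nilpotent groups with decidable single equations have bounded Hirsch length. The theorem allows torsion, and the generators may be counted over any number field of scalars without changing $c(n)$.

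\subsection{Relationship to number theory and logic}

We will show that long commutators in any nilpotent group carry out multiplication in some number field $K$, which we do not get to choose. Commutators of length $c$ only produce polynomials of degree at most $c$. We therefore need undecidability over the ring of integers $\OO_K$ for a {\em single} polynomial equation, with control of its degree as $K$ varies.

Koymans and Pagano \cite{kp} and Alp\"oge, Bhargava, Ho, and Shnidman \cite{abhs} proved the conjecture of Denef and Lipshitz \cite{dl} that $\Z$ is diophantine in $\OO_K$. The size of the resulting definition depends on $K$. When $K$ has a real place, sums of squares bring the degree down to four, but that device is missing for totally imaginary fields. Bounds that are uniform over quadratic fields were given by Sun \cite{sun} and Zhang \cite{zhang}. We prove in Theorem~\ref{uniform} that {\em one polynomial with parameters defines $\Z$ in every $\OO_K$}. As far as we know, this gives the first bounds on the degree and the number of unknowns that hold for all number fields.

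Several ingredients of that proof are due to others. Reading integers off the formal group of a rank-one elliptic curve is the method of Poonen \cite{poonen}. The use of prime values of linear forms to control ranks comes from \cite{kp,abhs}. Comparing a curve with its conjugate is an idea from OpenAI's work on Hilbert's Tenth Problem over $\Q$ \cite{openai}. Closest to us are Bhargava and Burungale \cite{bb}, who define $\Z$ in each totally real field, by equations depending on the field. They use a rank-one cubic twist, the Frobenius endomorphisms of the twist and its conjugate, and constellations of primes. Our Lemmas~\ref{rankone} and~\ref{link} are versions of their tools, and we prove them in the form we need. What we add is a size argument in $\OO_K$, based on Roth's theorem, in which no exponent depends on the field.

\subsection{Nilpotent groups}\label{prelim}

Write $G_1=G$ and $G_{j+1}=[G_j,G]$, and nest commutators to the left, so that $[x,y,z]=[[x,y],z]$. Commutators make
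$$\g=\bigoplus_j\g_j,\qquad \g_j=(G_j/G_{j+1})\otimes\Q,$$
into a graded Lie algebra generated by $\g_1$. The image of $G$ in $\g_1$ is a lattice $\Lambda$. The image of $[x_1,\dots,x_j]$ in $\g_j$ is the nested bracket of the images of the $x_i$ in $\Lambda$. If $G$ is torsion-free of step $c$, then $\g_j\ne0$ for all $j\le c$.

We call a number field $k$ a {\em field of scalars} for $G$ if the $\g_j$ have $k$-vector space structures for which the bracket is $k$-bilinear. One can always take $k=\Q$, and then $\dim\g_1$ is at most the number of generators. The $\OO_k$-points of a unipotent matrix group over $k$ have $k$ as a field of scalars.

If $g_1,\dots,g_r$ generate the nilpotent group $G$, then every element of $G_{j+1}$ is a product $[h_1,g_1]\cdots[h_r,g_r]$ with $h_i\in G_j$; see \cite[\S1.2]{segal}. By induction, for each $j$ there is a word $u_j(\mathbf z)$, with constants, whose set of values is exactly $G_j$.

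\section{Rings of integers}

Let $\omega$ be a primitive cube root of unity. In this section $L$ is a quadratic extension of a number field containing $\omega$, and $\sigma$ is the nontrivial automorphism of this extension. Thus $\sigma$ fixes $\Z[\omega]$ pointwise.

For a prime $v$ of $L$ put $H_v=L_v^\times/L_v^{\times3}$. The cubic Hilbert symbol $(\ ,\ )_v$ is a perfect alternating pairing on $H_v$. If $v\nmid3$ and $z$ is a unit at $v$, then $(z,z')_v=1$ exactly when $z$ is a cube modulo $v$ or $3\mid v(z')$. Since $L$ has no real places, the reciprocity law reads $\prod_v(z,z')_v=1$ for $z,z'\in L^\times$. We also note that $1+N\OO_v$ consists of cubes if the integer $N$ is divisible by $9$ and by $v$.

We will twice use {\em Kai's theorem} \cite[Theorem 1.1]{kai}, in the following form. {\em Suppose finitely many polynomials of degree one in $\OO_L[X,Y]$ have pairwise linearly independent linear parts, and no prime divides all values of their product. Then at some point of $\OO_L^2$ their values generate distinct prime ideals.} (Kai gives an asymptotic count, to which proper prime powers and repeated ideals contribute negligibly.)

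\begin{lemma}\label{noncube}
Let $g\in L^\times$ have valuation $1$ at a prime $\q\nmid3$. Let $N$ be a positive integer divisible by $9$ and by every prime at which $g$ is not a unit. Then there is $\lambda\in\OO_L$, prime to $N$, such that $g$ is a noncube modulo every prime element $\alpha\equiv\lambda\pmod N$.
\end{lemma}

\begin{proof}
Choose $\lambda$ to be a noncube modulo $\q$ and congruent to $1$ modulo the prime-to-$\q$ part of $N\OO_L$. Then $(\alpha,g)_v$ is nontrivial at $\q$, trivial at the other primes dividing $N$, and trivial at primes not dividing $N\alpha$. By reciprocity it is nontrivial at $\alpha$.
\end{proof}

For $d\in L^\times$ let $E_d$ be the elliptic curve $y^2+dy=x^3$. The ring $\Z[\omega]$ acts on it by $\omega(x,y)=(\omega x,y)$.

\begin{lemma}[compare {\cite[\S3.1]{bb}}]\label{rankone}
There is a nonzero $d\in\OO_L$ such that $E_d(L)$ has rank one over $\Z[\omega]$ and $d/\sigma d$ has valuation $1$ at some prime not dividing $3$.
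\end{lemma}

\begin{proof}
We use descent by $\theta=1-\omega$, whose kernel is $\{O,(0,0),(0,-d)\}$; see \cite[Chapter X]{silverman}. Over $L$ or $L_v$, the function $y$ induces an injective homomorphism from the points modulo $\theta$ to the multiplicative group modulo cubes. Its image contains $d$ and depends only on $d$ modulo cubes. Over $L$, the dimension of the image over $\mathbb F_3$ is one more than the $\Z[\omega]$-rank.

Let $W_v(d)\subset H_v$ be the local image. Since $E_d(L_v)$ has a submodule of finite index isomorphic to $\OO_v$, we have $|W_v(d)|=3|\OO_v/\theta|$, while $|H_v|=9|\OO_v/3|$. So $W_v(d)$ has half the dimension of $H_v$. For $v\nmid3$ it follows that $W_v(d)=\langle d\rangle$ if $v(d)=1$. If $v\nmid 3$ and $v(d)=0$, then $y(y+d)=x^3$ forces $3\mid v(y)$, so $W_v(d)$ is the group of unit classes. The global image lies in
$$\Sel(d)=\{z\in L^\times/L^{\times3}: z\in W_v(d)\text{ for all }v\}.$$

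First we find $d_0$ with $\Sel(d_0)=\langle d_0\rangle$. Let $S$ be a finite set of primes that contains those above $3$ and generates the class group. Put $H=\bigoplus_{v\in S}H_v$, paired by the product of the Hilbert symbols, and $W=\bigoplus_{v\in S}W_v(1)$. The group $U$ of $S$-units modulo cubes embeds in $H$, because the cube root of an element of the kernel generates an unramified abelian extension in which $S$ splits completely. Both $U$ and $W$ have dimension $|S|+[L:\Q]/2=\frac12\dim H$. Hence $U+W$ and $(U\cap W)^\perp$ have equal dimension, and so they have a common complement in $H$. Let $\xi_1,\dots,\xi_r$ be a basis of this complement, and put $\xi_0=-(\xi_1+\dots+\xi_r)$.

By weak approximation and Dirichlet's theorem for ray classes, there are $q_0,\dots,q_r\in L^\times$ with images $\xi_0,\dots,\xi_r$ in $H$, whose divisors away from $S$ are distinct primes $\q_0,\dots,\q_r$. Put $S'=S\cup\{\q_0,\dots,\q_r\}$. The primes fixed by $\sigma$ have density zero, so by choosing $\q_0$ last we can arrange that $\sigma\q_0\notin S'$. Let $d_0$ be $q_0\cdots q_r$, multiplied by the cube of an $S$-unit to make it integral. It is a local cube at each prime of $S$.

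After division by a power of $d_0$, an element of $\Sel(d_0)$ has the form $z\prod_{i\ge1}q_i^{e_i}$ with $z\in U$. The conditions at $S$ give $\sum e_i\xi_i\in U+W$. So all $e_i$ vanish modulo $3$, and $z\in U\cap W$. The condition at $\q_i$ now says that $z$ is a cube there, and reciprocity for $(z,q_i)$ gives $z\perp\xi_i$. As $z$ is also orthogonal to $(U\cap W)^\perp$, it is trivial. Thus $\Sel(d_0)=\langle d_0\rangle$.

Next we create a point. Take a positive integer $N$ divisible by $9$ and by the primes of $S'$, and let $\lambda$ come from Lemma~\ref{noncube} for $g=d_0$. Consider
$$p_1=\lambda+NY,\qquad p_3=\lambda+NX,\qquad p_2=p_1+N^3d_0p_3.$$
These are units at the primes dividing $N$. Modulo any other prime, $p_1$ and $p_3$ are arbitrary in a field of at least four elements, so all three can be made nonzero. By Kai's theorem we may give $X,Y$ values for which the $p_i$ generate distinct primes. Put $d=d_0p_1p_2p_3$. Then $d/\sigma d$ has valuation $1$ at $\q_0$, and $d/d_0\equiv\lambda^3\pmod N$ is a local cube at each prime of $S'$.

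Whenever $a+b+c=0$, the point $(-ab,a^2b)$ lies on $E_{abc}$. Taking $(a,b,c)=(p_1,-p_2,N^3d_0p_3)$ shows that the global image for $E_d$ contains $p_2/p_1$, which is independent of $d$. It remains to see that these two classes generate $\Sel(d)$.

Using them, we can adjust any $z\in\Sel(d)$ to have valuation divisible by $3$ at $p_1$ and $p_2$. Then $(z,d_0)_v=1$ for all $v\ne p_3$: at $S$ because $d_0$ is a cube, at $\q_i$ because $z\in\langle d_0\rangle$ locally, and elsewhere because both are unit classes. By reciprocity the symbol is also trivial at $p_3$. Since $d_0$ is a noncube modulo $p_3$, the valuation of $z$ at $p_3$ is divisible by $3$ as well. The conditions defining $\Sel(d)$ now make $z$ a cube at each $p_i$, and hence $z\in\Sel(d_0)=\langle d_0\rangle$. Being a cube at $p_3$, it is trivial.
\end{proof}

Fix such a $d$, write $E=E_d$, and let $P$ generate $E(L)$ modulo torsion. Each $Q\in E(L)$ differs by a torsion point from $mP$ for a unique $m\in\Z[\omega]$, which we call $\ind Q$. Our plan is to force an element $u\in\OO_L$ to be congruent to $\ind Q$ modulo something so large that they must be equal. The next lemma supplies the estimates. Write $\|z\|$ for the absolute value of the norm from $L$ to $\Q$, and put
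$$\Phi(X,Z)=X(X+Z)(X+2Z),\qquad M(X,Z)=\prod_{\tau:L\to\mathbb C}\max(|\tau X|,|\tau Z|).$$

\begin{lemma}\label{size}
There is a constant $C\ge1$, depending on $L$ and $E$, such that the following hold for all nonzero $Z\in\OO_L$.
\begin{enumerate}
\item If $X\in\OO_L$ and $\Phi(X,Z)\ne0$, then $M(X,Z)\le C\|\Phi(X,Z)\|^2$.
\item If $O\ne Q\in E(L)$ and $Zx(Q)\in\OO_L$, then $(1+|\ind Q|)^{[L:\Q]}\le C\|Z\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For complex $z$ we have
$$|\Phi(z,1)|\gg\max(1,|z|)^3\min(1,|z|,|z+1|,|z+2|).$$
Putting $\beta=X/Z$ and multiplying over the embeddings gives
$$\|\Phi(X,Z)\|\gg M(X,Z)^3\prod_\tau\min(1,|\tau\beta+j_\tau|)$$
for some $j_\tau\in\{0,1,2\}$, equal for conjugate embeddings. Roth's theorem over $L$ \cite[Theorem 6.2.3]{bg} says that for each of the finitely many choices of $(j_\tau)$ and each $\kappa>2$, the last product is $\gg H_L(\beta)^{-\kappa}$ when it is nonzero. Here $H_L(\beta)$ is the multiplicative height relative to $L$, which is at most $M(X,Z)$. Taking $\kappa=5/2$ proves (1).

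By Siegel's theorem \cite[Theorem IX.3.1]{silverman}, the archimedean places contribute a proportion tending to zero of the logarithmic height of $x(Q)$. That height grows like $|\ind Q|^2$. The remaining contribution is the logarithm of the norm of the denominator ideal of $x(Q)$, which is at most $\log\|Z\|$. So $\log\|Z\|\gg|\ind Q|^2$ for all but finitely many $Q$, and (2) follows.
\end{proof}

From now on $N$ denotes a fixed integer $N>C^{13}$ divisible by $18$, by $d\,\sigma d$, and by the discriminant of $L$. Let $\lambda$ come from Lemma~\ref{noncube} for this $N$ and $g=d/\sigma d$.

For $z\in L$ and nonzero $\alpha\in\OO_L$, we write $z\equiv0\pmod\alpha$ if $v(z)\ge v(\alpha)$ for every prime $v\mid\alpha$. This is an existential condition: it says that $z(1+\alpha s)=\alpha r$ for some $r,s\in\OO_L$. Let $t=-x/y$ be the usual parameter at $O$ on $E$. We define $\Ratio(\alpha;A,B,u)$ to mean that $A,B$ are affine points of $E(L)$ with nonzero coordinates and
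$$\frac1{x(A)}\equiv\frac1{x(B)}\equiv t(A)\equiv0,\qquad \frac{t(B)}{t(A)}\equiv u\pmod\alpha.$$
We define $\Link(\alpha;Q,u)$ to mean that there are $A,B,A'\in E(L)$ with
$$\Ratio(\alpha;A,B,u),\quad \Ratio(\sigma\alpha;A',3P-A,0),\quad \Ratio(\sigma\alpha;A',3Q-B,0).$$

\begin{lemma}[compare \cite{openai} and {\cite[Lemma 3.6]{bb}}]\label{link}
Let $\alpha,u\in\OO_L$ with $\alpha\equiv\lambda\pmod N$.
\begin{enumerate}
\item If $\Link(\alpha;Q,u)$ holds, then $\alpha$ divides $u-\ind Q$.
\item If $\alpha$ is prime, then $\Link(\alpha;mP,m)$ holds for every nonzero $m\in\Z[\omega]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A prime $v\nmid N$ is odd, unramified over $\Q$, and of good reduction. The points with $v(x)<0$ reduce to $O$, and on them the formal logarithm is a series $t+\sum_{i\ge2}c_it^i/i$ with $c_i\in\OO_v$ \cite[IV.5, VII.2]{silverman}. So for such a point $A$,
$$\log A\in t(A)\bigl(1+t(A)\OO_v\bigr).$$
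The logarithm extends to a $\Z[\omega]$-linear map $E(L_v)\to L_v$, whence $\log A=\ind A\cdot\log P$ on $E(L)$. Consequently, if $A,B\ne O$ in $E(L)$ both reduce to $O$, then $t(B)/t(A)$ and $\ind B/\ind A$ have the same valuation, and when it is nonnegative,
\begin{equation}\label{ratio}
t(B)/t(A)-\ind B/\ind A\in t(A)\OO_v.
\end{equation}

For (1), put $a=\ind A$, $b=\ind B$, and $m=\ind Q$. By \eqref{ratio}, the three conditions give $\alpha\mid b-ua$, $\sigma\alpha\mid3-a$, and $\sigma\alpha\mid3m-b$. Indices are fixed by $\sigma$, so $\alpha$ also divides $3-a$ and $3m-b$. Thus $\alpha\mid3(m-u)$, and $\alpha$ is prime to $3$.

For (2), let $\pi$ be the Frobenius endomorphism of $E$ over $\OO_L/\alpha$. It commutes with $\omega$, so it lies in $\Z[\omega]$. It is inseparable, so it kills the invariant differential. This means that $\alpha\mid\pi$, and hence also $\sigma\alpha\mid\pi$. Now $\sigma$ identifies $E_d$ modulo $\sigma\alpha$ with $E_{\sigma d}$ modulo $\alpha$. The latter curve is obtained from $E_d$ by $(x,y)\mapsto(s^2x,s^3y)$, where $s^3=\sigma d/d$ is a noncube modulo $\alpha$. Its Frobenius is therefore $\zeta\pi$ for a cube root of unity $\zeta\ne1$. So $(1-\pi)P$ reduces to $O$ at $\alpha$, and $(1-\zeta\pi)P$ reduces to $O$ at $\sigma\alpha$.

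Put $a'=(1-\zeta^{-1})(1-\zeta\pi)$ and $a=3-\pi a'$. Both are nonzero because $\alpha\mid\pi$. Also $1-\pi$ divides $a$, because $(1-\zeta^{-1})(1-\zeta)=3$. Take $A=aP$, $B=mA$, and $A'=a'P$. Then $3P-A=\pi A'$ and $3mP-B=m\pi A'$, and all three conditions follow from \eqref{ratio}.
\end{proof}

\begin{theorem}\label{uniform}
There is a polynomial $\Psi(u,\mathbf a,\mathbf x)$ with integer coefficients such that, for every number field $K$, some tuple $\mathbf a$ from $\OO_K$ satisfies
$$\Z=\{u\in\OO_K:\Psi(u,\mathbf a,\mathbf x)=0\text{ for some tuple $\mathbf x$ from }\OO_K\}.$$
\end{theorem}

\begin{proof}
Choose a quadratic extension of $K$ containing $\omega$, and a quadratic extension $L$ of that field, so that $[L:K]=4$. We claim that $u\in\OO_L$ lies in $\Z[\omega]$ if and only if either $\Phi(u,1)=0$ or the following holds.
\begin{quote}
$(*)$ There are an affine point $Q\in E(L)$ and $Y,Z,\alpha\in\OO_L$, with $YZ\ne0$, $Zx(Q)\in\OO_L$, and $\alpha\equiv\lambda\pmod N$, such that $\Link(\alpha+j\eta;Q,u)$ holds for $j=0,1,2$. Here $D=Z\,\Phi(u,1)^2$ and $\eta=ND^6Y$.
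\end{quote}
The roots of $\Phi(u,1)$ are integers, so assume $\Phi(u,1)\ne0$.

If $u\in\Z[\omega]$, take $Q=uP$ and any denominator $Z$ for $x(Q)$. The three polynomials $\lambda+NX+jND^6Y$ satisfy the hypotheses of Kai's theorem; to check the local condition, set $Y=0$. So we can make them distinct primes, which forces $Y\neq0$. Then $(*)$ holds by Lemma~\ref{link}(2).

Conversely, suppose $(*)$ holds and put $m=\ind Q$. By Lemma~\ref{size},
$$\|u-m\|\le(1+|m|)^{[L:\Q]}M(u,1)\le C^2\|D\|.$$
The elements $\alpha+j\eta$ are prime to $N$ and hence nonzero, so Lemma~\ref{size}(1) also gives
$$C^{13}\|D\|^6<\|\eta\|\le M(\alpha,\eta)\le C\max_j\|\alpha+j\eta\|^6.$$
Thus $\|\alpha+j\eta\|>C^2\|D\|\ge\|u-m\|$ for some $j$. But $\alpha+j\eta$ divides $u-m$ by Lemma~\ref{link}(1). Hence $u=m$, which proves the claim.

Denef \cite{denef} showed that $\Z$ is diophantine in $\Z[\omega]$. Combining his definition with the claim, we get an existential definition of $\Z$ in $L$. It uses the field operations, $\sigma$, inequations, and the assertion that certain elements are integral. The formula is the same for every $K$: only the parameters $d,N,\lambda$ and the coordinates of $P$ change.

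It remains to translate this into one equation over $\OO_K$, again in a way that does not depend on $K$. Fix a $K$-basis of $L$ beginning with $1$, and treat its multiplication table and the matrix of $\sigma$ as further parameters. An element of $L$ is then a quadruple of fractions of elements of $\OO_K$. It is integral exactly when it is a root of a monic quartic over $\OO_K$. An element $z\in\OO_K$ is nonzero exactly when $zr=(2s-1)(3s-1)$ is solvable in $\OO_K$, by the Chinese Remainder Theorem. Finally, ``$f=0$ or $g=0$'' becomes $fg=0$, and ``$f=0$ and $g=0$'' becomes $f^2-\epsilon g^2=0$, where the parameter $\epsilon\in\OO_K$ is a nonsquare.
\end{proof}

Fix a recursively enumerable set $\cS\subset\Z$ that is not recursive. By the Davis--Putnam--Robinson--Matiyasevich theorem it is diophantine over $\Z$. Restricting the unknowns to $\Z$ by means of $\Psi$, and combining equations as above, gives the following.

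\begin{corollary}\label{bounded}
There are absolute constants $\delta,\nu$ with this property. For every number field $K$ there is a polynomial $f_K\in\OO_K[t,y_1,\dots,y_\nu]$ of degree at most $\delta$ such that an integer $t$ lies in $\cS$ if and only if $f_K(t,\mathbf y)=0$ is solvable in $\OO_K$. In particular, single equations of degree at most $\delta$ in $\nu$ unknowns are undecidable over every $\OO_K$.
\end{corollary}

\section{Higher-step groups}

We now transfer Corollary~\ref{bounded} to groups. Our equations will have coefficients in the field of scalars $k$, and their intended solutions will be integers. An arbitrary solution, however, will only be known to give values in an extension $K$. So we first put the corollary in a form that allows for this.

\begin{lemma}\label{promise}
Let $K/k$ be an extension of number fields of degree $h$. There is a polynomial $f\in k[t,\mathbf x]$ of degree at most $2h\delta$ such that $f(t,\mathbf x)=0$ has a solution in $\Z$ if $t\in\cS$, and has no solution in $\OO_K$ if $t\in\Z\setminus\cS$.
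\end{lemma}

\begin{proof}
Substitute $y_i=\sum_l b_lx_{il}$ in $f_K$, where $\{b_l\}$ is a $\Z$-basis of $\OO_K$. Expand the result in a $k$-basis of $K$, and let $g_1,\dots,g_h\in k[t,\mathbf x]$ be the components. A zero of $f_K$ in $\OO_K$ gives a common zero of the $g_i$ in $\Z$. A common zero of the $g_i$ in $\OO_K$ gives a zero of $f_K$ in $\OO_K$. Now combine the $g_i$ in pairs using $X^2-\epsilon Y^2$, where $\epsilon\in\Z$ is a nonsquare in $K$. After $\lceil\log_2h\rceil$ rounds one polynomial is left, and the degree has grown by a factor less than $2h$.
\end{proof}

The heart of the argument is a statement about multilinear forms. Let $V$ be a $k$-vector space and let $T:V^{\otimes e}\to k$ be linear. We refer to $T$ as a {\em form} with $e$ {\em slots}. For $j\le e$, call $\Theta\in V^{\otimes j}$ {\em null} if $T(\Theta\otimes\Theta')=0$ for all $\Theta'\in V^{\otimes(e-j)}$. A {\em padding} is a linear map $\iota:V^{\otimes m}\to V^{\otimes j}$ that places its argument in $m$ prescribed slots and a fixed tensor in the other $j-m$ slots.

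Put $\mu(h)=2\delta nh^2+1$, where $n$ is a given bound for $\dim V$. We say that $T$ {\em multiplies} if there are a field extension $K/k$ of finite degree $h$, an integer $m\ge\mu(h)$, a padding $\iota$ defined on $V^{\otimes m}$, and nonzero $k$-linear maps $\ell_1,\dots,\ell_m:V\to K$, such that
\begin{equation}\label{mult}
\iota(\Theta)\text{ is null}\quad\Longrightarrow\quad\ell(\Theta)=0.
\end{equation}
Here $\ell:V^{\otimes m}\to K$ is given by $\ell(v_1\otimes\dots\otimes v_m)=\ell_1(v_1)\cdots\ell_m(v_m)$.

\begin{lemma}\label{tensor}
There is a number $c(n)$, independent of $k$, such that if $\dim_kV\le n$, then every nonzero form on $V$ with at least $c(n)$ slots multiplies.
\end{lemma}

\begin{proof}
A {\em contraction} of $T$ is a form obtained by filling a block of consecutive slots with a fixed tensor, or by doing this any number of times. If a contraction of $T$ multiplies, then so does $T$. Indeed, a filled block that comes after the $j$ slots of the padding can be ignored, and any other filled block can be added to the padding.

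The {\em radical} of a slot is the space of vectors which, placed in that slot, make the form vanish. The {\em rank} of the slot is the codimension of its radical. Contraction can only enlarge the radicals of the remaining slots. We show by induction on $r$ that there is a number $e_r$, depending only on $n$ and $r$, such that a nonzero form multiplies if it has at least $e_r$ slots, all of rank at most $r$. Then $c(n)=e_n$ will do. For $r=1$ the form is a product of linear functionals, and we take $K=k$ and $e_1=\mu(1)$.

Let $r>1$. We will prove the following claim.
\begin{quote}
Given $p,s\ge0$, there is $p'$, depending only on $n,p,s$, with this property. Let $T$ be a nonzero form with at least $p'+s$ slots, all of rank at most $r$, whose last $s$ slots have rank less than $r$. Then either $T$ multiplies, or it has a nonzero contraction with at least $p+s+1$ slots whose last $s+1$ slots have rank less than $r$.
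\end{quote}
This suffices. Starting with enough slots, we can apply the claim for $s=0,1,\dots,e_{r-1}-1$ in turn. If none of the forms encountered multiplies by the first alternative, we fill the initial block of the last one so as to leave a nonzero form with $e_{r-1}$ slots, all of rank less than $r$. That form multiplies by induction.

To prove the claim, put $b=n^{p+s}$, $m=\mu(b)$, and $p'=p+b(3m)^{b^2}$. Say $T$ has $q+s$ slots, with $q\ge p'$. For $0\le j\le q$ let $F_j$ be the vector space of forms obtained by filling slots $j+1,\dots,q$ of $T$ with an arbitrary tensor; thus $F_q=kT$. Placing $v\in V$ in slot $j$ gives a linear map
$$\rho_j(v):F_j\to F_{j-1}.$$
If for some $j>p$ a nonzero member of $F_j$ has rank less than $r$ in slot $j$, then it is the contraction we want. So suppose not. Then for $p<j\le q$, all nonzero members of $F_j$ have the same radical in slot $j$ as $T$ does. Choosing $a_j$ outside this radical makes $\rho_j(a_j)$ injective. Hence
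$$1=\dim F_q\le\dim F_{q-1}\le\dots\le\dim F_p\le b.$$
By the choice of $p'$, there is a block of $(3m)^{b^2}$ consecutive slots $j$ on which all the $\rho_j(a_j)$ are isomorphisms. Use these to identify their sources and targets with one space $F$. On this block each $\rho_j(v)$ becomes an endomorphism of $F$, with $\rho_j(a_j)=1$.

For a sub-block $J=\{i+1,\dots,j\}$, let $\cA(J)\subset\End F$ be the span of the products $\rho_{i+1}(v_{i+1})\cdots\rho_j(v_j)$. These are the operators obtained by filling $J$ with a tensor. The space $\cA(J)$ contains $1$, increases with $J$, and has dimension at most $b^2$. Cut our block into $3m$ equal parts. If one part gives a smaller space than the whole, pass to that part and repeat. The dimension can drop at most $b^2-1$ times, so we arrive at a block $J$, cut into consecutive nonempty parts $J_1,\dots,J_{3m}$, with
$$\cA(J_1)=\dots=\cA(J_{3m})=\cA(J).$$
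Call this space $\cA$. It is an algebra, since $\cA\cA\subset\cA(J_1\cup J_2)\subset\cA$.

Let $U\subset F$ be a simple $\cA$-submodule. The image $\bar\cA$ of $\cA$ in $\End U$ is a simple algebra. Its center is a field $K$ of degree $h\le b$ over $k$, so $m\ge\mu(h)$. Choose a $K$-linear projection $\operatorname{pr}:\bar\cA\to K$ with $\operatorname{pr}(1)=1$. Because $\bar\cA\otimes_K\bar\cA^{\rm op}\cong\End_K\bar\cA$, there are $X_i,Y_i\in\bar\cA$ with
$$\operatorname{pr}(z)=\sum_iX_izY_i\qquad\text{for all }z\in\bar\cA.$$

For each $l=1,\dots,m$, leave one slot $j_l$ of $J_{3l-1}$ free and put $a_j$ in each of its other slots $j$. Fill $J_{3l-2}$ and $J_{3l}$ with tensors that act on $U$ as $X_i$ and $Y_i$, and sum over $i$. When $v$ is placed in the free slot, these three parts together act on $U$ as the scalar
$$\ell_l(v)=\operatorname{pr}\bigl(\rho_{j_l}(v)|_U\bigr)\in K.$$
Note that $\ell_l(a_{j_l})=1$. When $\Theta\in V^{\otimes m}$ is placed in the $m$ free slots, the whole block $J$ therefore acts on $U$ as $\ell(\Theta)$.

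Write $J=\{j'+1,\dots,j''\}$. Pick a nonzero form $\phi\in U\subset F_{j'}$, and a tensor $\Gamma\in V^{\otimes j'}$ with $\phi(\Gamma\otimes\,\cdot\,)\ne0$. Filling the first $j'$ slots with $\Gamma$ completes a padding $\iota:V^{\otimes m}\to V^{\otimes j''}$. For every $\psi\in U\subset F_{j''}$ we have
$$\psi\bigl(\iota(\Theta)\otimes\,\cdot\,\bigr)=\bigl(\ell(\Theta)\psi\bigr)(\Gamma\otimes\,\cdot\,),$$
where $\ell(\Theta)\psi$ is read in $F_{j'}$. If $\iota(\Theta)$ is null, the left side vanishes for every $\psi$. If $\ell(\Theta)\ne0$, the right side is nonzero for $\psi=\ell(\Theta)^{-1}\phi$. This proves \eqref{mult}, so $T$ multiplies.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a finitely generated nilpotent group with a field of scalars $k$. If $\dim_k\g_1\le n$ and $\g_{c(n)}\ne0$, then $\EP_1$ is undecidable in $G$. In particular, it is undecidable in every $n$-generator torsion-free nilpotent group of step at least $c(n)$.
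\end{theorem}

\begin{proof}
Put $V=\g_1$ and let $\beta_j:V^{\otimes j}\to\g_j$ be the nested bracket, which is surjective. Composing $\beta_{c(n)}$ with a nonzero $k$-linear functional gives a nonzero form $T$, for which every element of $\ker\beta_j$ is null. By Lemma~\ref{tensor}, $T$ multiplies; let $K,h,m,\iota,\ell_i$ be as in \eqref{mult}. Choose $a\in\Lambda$ outside the kernels of all the $\ell_i$, and rescale them so that $\ell_i(a)=1$.

The $\ell_i$ may be different, so an unknown may take different values in different slots. We correct this by linear algebra. Put $D=2h\delta$. The $\ell_i$ lie in a $k$-vector space of dimension at most $nh$. Choose disjoint sets $B_1,\dots,B_D\subset\{1,\dots,m\}$ in turn, each indexing a basis for the $k$-span of the maps not yet used. Since $m>Dnh$, some map $\ell_*$ is left over, and it lies in all of these spans. So there are $\gamma_i\in k$ with
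$$\ell_*=\sum_{i\in B_p}\gamma_i\ell_i\qquad(p=1,\dots,D).$$
Evaluating at $a$ shows that $\sum_{i\in B_p}\gamma_i=1$. For $v\in V$, define a tensor in the slots $B_p$ by
$$\eta_p(v)=\sum_{i\in B_p}\gamma_i\,(a\otimes\dots\otimes v\otimes\dots\otimes a),$$
where $v$ stands in slot $i$. The product of the $\ell_i$ over $B_p$ sends $\eta_p(v)$ to $\ell_*(v)$. Also $\eta_p(\xi a)=\xi\,a\otimes\dots\otimes a$ for $\xi\in\Z$.

Take $f(t,x_1,\dots,x_s)$ from Lemma~\ref{promise}. Setting $x_0=1$, write it as a $k[t]$-linear combination of monomials $x_{i_1}\cdots x_{i_D}$. Replace each monomial by the tensor that has $\eta_p(v_{i_p})$ in the slots $B_p$ and $a$ in all leftover slots, where $v_0=a$. This defines $\Theta(t,v_1,\dots,v_s)\in V^{\otimes m}$ satisfying
\begin{align}
\Theta(t,\xi_1a,\dots,\xi_sa)&=f(t,\xi_1,\dots,\xi_s)\,a^{\otimes m}\qquad(\xi_i\in\Z),\label{forward}\\
\ell\bigl(\Theta(t,v_1,\dots,v_s)\bigr)&=f\bigl(t,\ell_*(v_1),\dots,\ell_*(v_s)\bigr).\label{backward}
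\end{align}

Choose a positive integer $R$ with $R\ell_*(\Lambda)\subset\OO_K$, and let $V^{\otimes j}$ be the target of $\iota$. For $t\in\Z$ and $\mathbf r\in\{0,\dots,R-1\}^s$, consider the equation
\begin{equation}\label{lie}
\beta_j\bigl(\iota\,\Theta(t,r_1a+Ry_1,\dots,r_sa+Ry_s)\bigr)=0
\end{equation}
in unknowns $y_i\in\Lambda$. If $t\in\cS$, then $f$ has an integer zero $\xi_i=r_i+R\xi_i'$, and by \eqref{forward} we can solve \eqref{lie} for this $\mathbf r$ with $y_i=\xi_i'a$. Conversely, if \eqref{lie} has a solution, then \eqref{mult} and \eqref{backward} show that $f$ vanishes at the elements $r_i+R\ell_*(y_i)$ of $\OO_K$, and so $t\in\cS$.

Finally we turn \eqref{lie} into an equation in $G$. Its left side is a sum of powers of $t$ times nested brackets of length $j$, whose entries are unknowns and fixed vectors. Coefficients from $k$ can be absorbed into the fixed vector in the slot of $\ell_*$. After multiplying by a positive integer, we may assume that all fixed vectors lie in $\Lambda$ and all coefficients are integers. Lift the fixed vectors to $G$, and replace brackets by commutators, sums by products, and integer multiples by powers. This gives a word $w_{t,\mathbf r}(\mathbf y)$ with values in $G_j$, whose image in $\g_j$ is a fixed nonzero multiple of the left side of \eqref{lie}.

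Let $\varepsilon$ be the order of the torsion subgroup of $G_j/G_{j+1}$, and let $u_{j+1}$ be the word from Section~\ref{prelim}. Then \eqref{lie} is solvable in $\Lambda$ exactly when the single equation
$$w_{t,\mathbf r}(\mathbf y)^{\varepsilon}\,u_{j+1}(\mathbf z)=1$$
is solvable in $G$. This equation can be computed from $t$ and $\mathbf r$, since $t$ enters only through polynomial exponents and all other choices depend on $G$ alone. An algorithm for $\EP_1$, run once for each of the finitely many $\mathbf r$, would therefore decide membership in $\cS$.
\end{proof}

\begin{remark}
Can $c(n)$ be replaced by an absolute constant? We do not know. The arithmetic input is uniform, but the bound in Lemma~\ref{tensor} grows very rapidly with $n$, and our method says nothing about groups of small step. Some lower bound on the step is needed, because $\EP_1$ is decidable in the Heisenberg group \cite{dls}.
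\end{remark}

Taking $k=\Q$, we conclude that an $n$-generator nilpotent group with decidable $\EP_1$ has $\g_{c(n)}=0$, and hence Hirsch length at most $n+n^2+\dots+n^{c(n)-1}$.

\begin{thebibliography}{99}

\bibitem{abhs} L. Alp\"oge, M. Bhargava, W. Ho, and A. Shnidman, {\em Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field}, arXiv:2501.18774.

\bibitem{bb} M. Bhargava and A. Burungale, {\em Hilbert's tenth problem over totally real number fields}, arXiv:2612.08971.

\bibitem{bg} E. Bombieri and W. Gubler, {\em Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{denef} J. Denef, {\em Hilbert's tenth problem for quadratic rings}, Proc. Amer. Math. Soc. {\bf 48} (1975), 214--220.

\bibitem{dl} J. Denef and L. Lipshitz, {\em Diophantine sets over some rings of algebraic integers}, J. London Math. Soc. (2) {\bf 18} (1978), 385--391.

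\bibitem{dls} M. Duchin, H. Liang, and M. Shapiro, {\em Equations in nilpotent groups}, Proc. Amer. Math. Soc. {\bf 143} (2015), 4723--4731.

\bibitem{gmo} A. Garreta, A. Miasnikov, and D. Ovchinnikov, {\em Diophantine problems in solvable groups}, Bull. Math. Sci. {\bf 10} (2020).

\bibitem{kai} W. Kai, {\em Linear patterns of prime elements in number fields}, arXiv:2306.16983.

\bibitem{kp} P. Koymans and C. Pagano, {\em Hilbert's tenth problem via additive combinatorics}, arXiv:2412.01768.

\bibitem{levine} A. Levine, {\em Equations in virtually class 2 nilpotent groups}, arXiv:2009.10651.

\bibitem{openai} OpenAI, {\em Hilbert's tenth problem over the rational numbers}, preprint, 2026, github.com/openai/math.

\bibitem{poonen} B. Poonen, {\em Using elliptic curves of rank one towards the undecidability of Hilbert's tenth problem over rings of algebraic integers}, Algorithmic Number Theory (ANTS-V), Lecture Notes in Comput. Sci. 2369, Springer, 2002, 33--42.

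\bibitem{repin} N. N. Repin, {\em The solvability problem for equations in one unknown in nilpotent groups}, Math. USSR-Izv. {\bf 25} (1985), 601--618.

\bibitem{rom77} V. A. Roman'kov, {\em Unsolvability of the problem of endomorphic reducibility in free nilpotent groups and in free rings}, Algebra i Logika {\bf 16} (1977).

\bibitem{rom16} V. A. Roman'kov, {\em Diophantine questions in the class of finitely generated nilpotent groups}, J. Group Theory {\bf 19} (2016).

\bibitem{segal} D. Segal, {\em Words: notes on verbal width in groups}, Cambridge University Press, 2009.

\bibitem{silverman} J. H. Silverman, {\em The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem{sun} Z.-W. Sun, {\em On Diophantine equations over the integer rings of quadratic fields}, arXiv:2608.03992.

\bibitem{truss} J. K. Truss, {\em Equation-solving in free nilpotent groups of class 2 and 3}, Bull. London Math. Soc. {\bf 27} (1995).

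\bibitem{zhang} G.-R. Zhang, {\em 13 unknowns over quadratic integer rings and Lucas congruences}, arXiv:2608.30389.

\end{thebibliography}

\end{document}
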